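# Homology of the ordered configuration spaces of a complex

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a finite simplicial complex without circle components, the exponential generating function of the $i$th Betti numbers of its ordered configuration spaces is shown to be a polynomial in $t$, $e^t$ and $1/(1-t)$. The same holds for the numbers of torsion summands. The multiplicities of the irreducible representations of the symmetric groups are eventually polynomial, as conjectured for graphs by Hainaut, Knudsen and Wawrykow.

## Introduction.

Let $\mathcal C_n(X)$ be the space of $n$ distinct ordered particles in a finite complex $X$. Gal [G] wrote $\sum\chi(\mathcal C_n(X))t^n/n!$ as a product over the cells of $X$. We prove that each Betti number, taken separately, also has a closed form. If no component of $X$ is a circle, then for every $i$ and over every field
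$$\sum_n\dim H_i(\mathcal C_n(X))\,\frac{t^n}{n!}\ \in\ \mathbb Q\Big[t,\ e^t,\ \frac1{1-t}\Big].$$
There are parallel statements for integral homology (Theorem 2) and for the action of the symmetric groups (Theorem 3). The vertex factors of Gal's product lift to a sum over sets of vertices (Theorem 4), from which we read off growth rates.

The obstacle is that particles on a free edge remember their order, so the natural algebra of operations is not Noetherian [W]. We compare $X$ with the complexes obtained by cutting it at vertices, and arrange the comparison in a finite cochain complex. The cohomology of this complex does not change when a reservoir of commuting particles is attached at each such vertex. Once this is done, the long words on the edges split off as acyclic summands, and what remains is finitely generated (Theorem 1).

For connected manifolds of dimension at least two the Betti numbers are eventually polynomial, by Church [C] and Church–Ellenberg–Farb–Nagpal [CEFN]. Tosteson [T] extended this to complexes without local cut points. For graphs, Hainaut, Knudsen and Wawrykow [HKW] found the leading asymptotic term. In [HKW, §1.3] they left the exact behavior of the Betti numbers open and conjectured the graph case of Theorem 3. For graphs and the trivial representation, that theorem is due to An, Drummond-Cole and Knudsen [ADK].

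Our chain model follows Świątkowski's [Ś], in the algebraic form of [ADK]. A related decomposition at a vertex of a complex appears in [A]. The reservoirs are an algebraic version of the sinks of Chettih and Lütgehetmann [CL], which Ramos [R] connected with $\mathrm{FI}_d$-modules.

## 0. Definitions and conventions.

For a finite set $S$ of labels, $\mathcal C_S(X)$ is the space of injections $S\to X$.

A vertex $v$ of $X$ is *essential* if its link $L_v$ is disconnected and is not a pair of points. The set $P=P(X)$ of essential vertices is unchanged by subdivision. The components of $X-P$ are the *pieces*. Fix disjoint small cone neighborhoods of the essential vertices, and identify the punctured neighborhood of $v$ with $L_v\times[0,\infty)$, with $v$ at infinity. Each component $L_h$ of $L_v$ gives an *end* $h$ at $v$, which belongs to one piece. The number of ends at $v$ is $\operatorname{val}(v)$.

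Suppose $X$ is connected and is neither a point nor a circle. A piece containing a maximal edge is a one-dimensional manifold, hence an *interval*. In any other piece, every edge has nonempty link and every vertex has nonempty connected link. We call such pieces, and their ends, *thick*. An end $h$ is thick exactly when $L_h$ is not a point. Thus every essential vertex has at least three ends, or has two ends of which at least one is thick.

For $A\subset P$ we regard $X-A$ as a finite complex by removing small open cones. This does not change the equivariant homotopy types of its configuration spaces. It creates no point or circle components, and the essential vertices are $P-A$.

A *species* is a functor from finite sets and bijections to abelian groups or chain complexes. We call $|S|$ the *weight*, and put
$$(M\otimes M')(S)=\bigoplus_{S=S'\sqcup S''}M(S')\otimes M'(S'').$$
We use the following species:

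- $W$, equal to $\mathbb Z$ in weight one and to zero otherwise;
- $T=\bigoplus_nW^{\otimes n}$, spanned by words with distinct letters;
- $E$, equal to $\mathbb Z$ on every set, spanned by products of commuting variables $s^a$ with distinct labels $a$;
- $\mathrm{Ch}(X)$, the singular chains of $\mathcal C_S(X)$. It satisfies $\mathrm{Ch}(X\sqcup Y)\simeq\mathrm{Ch}(X)\otimes\mathrm{Ch}(Y)$.

An *operator* on $M$ is a map $W\otimes M\to M$, that is, a natural family $x^a:M(S)\to M(S\sqcup\{a\})$. Operators $x,y$ *commute* if $x^ay^b=y^bx^a$. This is a nontrivial condition even for $x=y$. An *$\mathrm{FI}_d$-module* is a species with $d$ operators that commute with each other and with themselves. Equivalently, it is an $E^{\otimes d}$-module. We write $\mathrm{FI}$ for $\mathrm{FI}_1$.

**Fact** (Sam–Snowden [SS, §7.1]). *Over a Noetherian ring, submodules of finitely generated $\mathrm{FI}_d$-modules are finitely generated. Over a field, the dimension of such a module in weight $n$ equals $\sum_{j=1}^dg_j(n)j^n$ for large $n$, where $g_j\in\mathbb Q[n]$.*

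The exponential generating function of these dimensions therefore lies in $\sum_{j=0}^d\mathbb Q[t]e^{jt}$. Filtering by powers of a prime $p$ gives the same for lengths over $\mathbb Z/p^r$. Over $\mathbb Z$ the torsion submodule is finitely generated, so it has bounded exponent.

A *filtered complex* is a species of chain complexes with a decomposition into graded species $K=\bigoplus_{A\subset P}K_A$, such that $\bigoplus_{A\subset Q}K_A$ is a subcomplex for each $Q\subset P$. *Filtered maps* preserve these subcomplexes. We say that the vertices of $A$ are *occupied* in $K_A$ and that the others are *empty*.

For $\alpha:P\to\{0,1,2\}$, let $K(\alpha)$ be the subquotient in which $v$ is unrestricted if $\alpha(v)=0$, occupied if $\alpha(v)=1$, and empty if $\alpha(v)=2$. We filter $\mathrm{Ch}(X)$ by the set of essential vertices visited by a singular simplex.

## 1. The chain model.

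In Sections 1–3, $X$ is connected and is neither a point nor a circle.

For a piece $U$, let $\mathcal M_U(S)$ be the space of configurations in $\mathcal C_S(U)$ together with a number $\ell_h\ge0$ for each end $h$ of $U$, such that no particle lies in $L_h\times[\ell_h,\infty)$. Forgetting the numbers is a homotopy equivalence onto $\mathcal C_S(U)$.

Let $\mathcal B_h(S)$ be the space of pairs $(\ell,\xi)$ with $\ell\geq0$ and $\xi\in\mathcal C_S(L_h\times(0,\ell))$. Such a pair acts on $\mathcal M_U$ by inserting $\xi$, shifted by $\ell_h$, and adding $\ell$ to $\ell_h$. Concatenation makes $\mathcal B_h$ a monoid, and the actions at different ends commute strictly.

Taking singular chains, with the shuffle product, we get differential graded algebras $B_h$ in species and modules $M_U$. Put $M=\bigotimes_UM_U$. A simplicial chain $y$ of $L_h$ and a label $a$ give an element $y^a\in B_h(\{a\})$, placed at height $1/2$ with $\ell=1$. Choose a vertex $o_h\in L_h$ and put $x_h^a=o_h^a$.

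Let $\Lambda_v$ and $\Lambda_h$ be the kernels of the augmentations on the simplicial chains of $L_v$ and $L_h$. As a complex, $\Lambda_v$ is the direct sum of the $\Lambda_h$ and the span of the differences $o_h-o_{h'}$. With $\sigma$ denoting suspension, put
$$K=\bigotimes_{v\in P}\big(\mathbb Z\oplus\sigma(W\otimes\Lambda_v)\big)\otimes M .$$
The vertex $v$ is occupied in the second summand of its factor. The differential is that of the tensor product plus $\sum_vd_v$, where $d_v(\sigma y^a\otimes z)=y^az$, with Koszul signs.

**Proposition 1.** *There is a filtered map $K\to\mathrm{Ch}(X)$ which is a quasi-isomorphism on every $K(\alpha)$. Consequently*
$$K(\alpha)\simeq\bigotimes_{\alpha(v)=1}\sigma(W\otimes\Lambda_v)\otimes\mathrm{Ch}(X-\operatorname{supp}\alpha).\tag{1}$$

*Proof:* Let $CL_v=L_v\times[0,\infty]/L_v\times\{\infty\}$. Let $\mathcal M(S)$ be the disjoint union of the products $\prod_U\mathcal M_U(S_U)$ over all decompositions $S=\bigsqcup S_U$. For $A\subset P$ and an injection $f:A\to S$ define
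$$\varphi:\prod_{v\in A}CL_v\times\mathcal M(S-fA)\to\mathcal C_S(X)$$
as follows. Keep the given configuration. If the $v$th coordinate is $(y,r)$ with $y\in L_h$, put the particle $f(v)$ at $(y,\ell_h+\frac12+r)$.

For $y\in\Lambda_v$ the cone chain $cy$ satisfies $\partial cy=y-c\partial y$. At $r=0$ the map $\varphi$ agrees with the action of $\mathcal B_h$. So replacing each $\sigma y$ by $cy$ and applying $\varphi$ defines a filtered chain map. By the five lemma it suffices to show that it is a quasi-isomorphism on each $K_A$.

The complex $\mathrm{Ch}(X)_A$ computes the homology of $\mathcal C_S((X-P)\cup A)$ relative to the complement of the closed set where all of $A$ is occupied. This closed set is a disjoint union of copies $Z_f$ of $\mathcal C_{S-fA}(X-P)$.

Consider the configurations in which each $f(v)$ lies in the open cone at $v$ and the other particles avoid $P$. They form an open neighborhood of $Z_f$ which contains the image of $\varphi$ and misses the other $Z_{f'}$. This neighborhood is also open in the product of the open cones with $\mathcal C_{S-fA}(X-P)$, so by excision we may compute in that product.

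There we can shrink the numbers $\ell_h$ in the formula for $\varphi$ to zero, and $\varphi$ becomes a product map. Since $c:\sigma\Lambda_v\to C_*(CL_v,L_v)$ is a quasi-isomorphism, the Künneth theorem completes the proof. $\square$

For an interval piece $I$ the projection $M_I\to H_0(M_I)=T$ is a quasi-isomorphism of modules. From now on we replace $M_I$ by $T$. One end of $I$ acts by left multiplication, and the other, if there is one, by right multiplication.

## 2. Thick pieces.

Let $\pi_a$ denote forgetting the particle $a$. A homology class on the label set $S$ is *primitive* if it is killed by $\pi_a$ for every $a\in S$.

Over a field, the first assertion below is due to Tosteson [T]. We need it over $\mathbb Z$, so we give a version of his argument, using the resolution by graphs of [BG].

**Proposition 2.** *Let $U$ be a thick piece, or $L_h\times(0,\infty)$ for a thick end $h$. Then $S\mapsto H^i(\mathcal C_S(U);\mathbb Z)$ is a finitely generated $\mathrm{FI}$-module for every $i$. If $F$ is a finite complex of free abelian groups, then for fixed $i$ and large $|S|$ the group $H_i(F\otimes \mathrm{Ch}(U)(S))$ has no nonzero primitive class.*

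*Proof:* In both cases $U$ is a connected open union of open simplices in a finite complex; in the second case use the suspension of $L_h$. Its vertices have nonempty connected links and its edges have nonempty links.

Filter the diagonal $\Delta\subset U^m$ by skeleta. By excision, an open $k$-simplex with link $L$ contributes to $H_*(U^m,U^m-\Delta)$ the homology of $(CL,L)^m$, shifted by $k(m-1)$. The homology of $(CL,L)$ vanishes below degree $2$ if $k=0$, and below degree $1$ if $k=1$. So $H_*(U^m,U^m-\Delta)$ is finitely generated and vanishes below degree $2(m-1)$.

For a graph $G$ with vertex set $S$, let $C^G$ consist of the cochains on $U^S$ that vanish on every simplex contained in some set $\{\xi_a\ne\xi_b\}$ with $ab\in G$. The sequence
$$\cdots\to\bigoplus_{|G|=2}C^G\to\bigoplus_{|G|=1}C^G\to C^{\emptyset}\to C^*(\mathcal C_S(U))\to0,$$
where $|G|$ counts edges, is exact, as one checks on each singular simplex. It is natural for injections of label sets.

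Filter the resolution by $r=|S|-|\pi_0G|$. If the components of $G$ form the partition $\rho$, with diagonal $\Delta_\rho$, then $C^*(U^S,U^S-\Delta_\rho)\subset C^G$ is a quasi-isomorphism. The complex of graphs with components $\rho$ has free homology $\Gamma_\rho$, concentrated on graphs with $r$ edges [V]. So the $i$th cohomology of the $r$th graded piece is
$$\bigoplus_\rho H^{i+r}(U^S,U^S-\Delta_\rho)\otimes\Gamma_\rho .$$

By the vanishing above and the Künneth theorem, this is zero for $r>i$. For $r\le i$, at most $2i$ labels lie in blocks of size greater than one. Since $U$ is connected, a class of degree at most $2i$ is a sum of classes pulled back from products involving at most $2i$ of the remaining labels. Hence each of these $\mathrm{FI}$-modules is finitely generated, and the Fact gives the first assertion.

By filtering $F$, the integral cohomology groups $H^j$ of $F\otimes\mathrm{Ch}(U)$ are also finitely generated $\mathrm{FI}$-modules. The module $\operatorname{Hom}(H_i,\mathbb Q/\mathbb Z)$ is an extension of the torsion of $H^{i+1}$ by $H^i\otimes\mathbb Q/\mathbb Z$, so it is generated in bounded weight. A primitive class of larger weight pairs trivially with it, and is therefore zero. $\square$

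Define chain maps $\mathrm{ad}^k:W^{\otimes(k+1)}\otimes\Lambda_h\to B_h$ by
$$\mathrm{ad}^k(a_1\cdots a_kb\otimes y)=[x_h^{a_1},[\dots,[x_h^{a_k},y^b]\dots]].$$

**Proposition 3.** *Let $h,h'$ be ends of a thick piece $U$.*

(a) *The commutator $[x_h^a,x_h^b]$ is a boundary in $B_h$. For all large $N$, $\mathrm{ad}^N$ is null-homotopic as a map of species.*

(b) *The operator $x_h$ makes each $H_i(M_U)$ a finitely generated $\mathrm{FI}$-module, on which $x_h-x_{h'}$ is nilpotent.*

*Proof:* (a) The vertex $o_h$ lies on an edge of $L_h$, and two particles can be exchanged in the product of that edge with an interval. This gives the first claim.

For fixed labels $S=\{a_1,\dots,a_N,b\}$, the map $\mathrm{ad}^N$ defines a class in $H_0(\Lambda_h^\vee\otimes B_h(S))$. Forgetting $a_j$ turns $x_h^{a_j}$ into the empty configuration of length one. This is joined by a path to the unit, so the bracket becomes null-homotopic. Forgetting $b$ sends $y$ through a constant map, which is null-homotopic on $\Lambda_h$. The class is thus primitive, and it vanishes for large $N$ by Proposition 2. The symmetric group permutes the orderings of $S$ freely, so a null-homotopy for one ordering extends equivariantly.

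(b) On homology $\pi_ax_h^a=1$, and $\pi_bx_h^a=x_h^a\pi_b$ for $b\neq a$. Hence $\prod_{a\in S}(1-x_h^a\pi_a)$, taken in any order, sends each class to a primitive one. It changes the class by an element of the image of $x_h$. So the primitive classes generate under $x_h$, and they have bounded weight by Proposition 2.

The operator $x_h-x_{h'}$ commutes with $x_h$ on homology, preserves primitive classes and raises weight. It is therefore nilpotent. $\square$

## 3. The cutting complex.

In this section homology has coefficients in $\mathbb Z$, $\mathbb Z/p^r$ or a field. Let $K$ be any filtered complex, let $v\in P$, and let $\beta:P-\{v\}\to\{0,1,2\}$. Write $(\beta,j)$ for the extension of $\beta$ with value $j$ at $v$. The exact sequence $0\to K(\beta,2)\to K(\beta,0)\to K(\beta,1)\to0$ gives a three-term complex
$$H_jK(\beta,0)\to H_jK(\beta,1)\to H_{j-1}K(\beta,2).\tag{2}$$
Connecting maps at different vertices anticommute, and all other squares commute. With the usual signs these maps therefore form a finite cochain complex, the *cutting complex*
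$$\mathrm{Cut}_i^k(K)=\bigoplus_{\sum_v\alpha(v)=k}H_{i-|\alpha^{-1}(2)|}K(\alpha).$$
Denote its cohomology by $\mathcal H_i^k(K)$, and put $\mathcal H_i^k(X)=\mathcal H_i^k(\mathrm{Ch}(X))$. For $\mathrm{Ch}(X)$ the term $\mathrm{Cut}_i^0$ is $H_i(\mathcal C_\bullet(X))$. By (1), all the other terms come from complexes with fewer essential vertices.

Call two essential vertices *equivalent* if they are joined by a chain of thick pieces, and let $d(X)$ be the number of classes. For a graph $d(X)=|P|$. If $P\ne\emptyset$ and $X$ has no maximal edge, then $d(X)=1$.

**Theorem 1.** *If $X$ is connected and $P\neq\emptyset$, then each species $\mathcal H_i^k(X)$ admits the structure of a finitely generated $\mathrm{FI}_{d(X)}$-module.*

*Remark:* The terms of the cutting complex may grow like $n!$. The theorem says that this growth cancels in cohomology.

*Proof of Theorem 1:* The case of a field follows by extension of scalars from $\mathbb Z$ or $\mathbb Z/p$.

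Call the groups
$$G_j=\operatorname{coker}\big(H_{j+1}K(\beta,1)\to H_jK(\beta,2)\big),$$
for all $j$ and $\beta$, the *$v$-cokernels* of $K$. The cohomology of (2) is, from left to right, $G_j$, $0$, $G_{j-1}$. The spectral sequence that begins with the differential at $v$ gives two principles.

(I) A filtered map which, for one vertex $v$, is an isomorphism on all $v$-cokernels is an isomorphism on $\mathcal H$.

(II) A filtered operator which vanishes on all $v$-cokernels vanishes on the quotients of a finite filtration of $\mathcal H_i^k$. This filtration is preserved by all filtered operators.

We now take $K$ to be the model of Section 1. Fix $N\ge1$ that satisfies Proposition 3(a) at all thick ends.

**Step 1.** *Attaching reservoirs does not change $\mathcal H$.*

For each $v\in P$ take a copy $E_v$ of $E$, with variables $s_v^a$. For each end $h$ at $v$ put
$$Y_h=(W\otimes\mathbb Zo_h)\oplus\bigoplus_{k=0}^{N-1}W^{\otimes(k+1)}\otimes\Lambda_h ,\qquad Y_v=\bigoplus_hY_h.$$
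Define $\delta:Y_h\to E_v\otimes B_h$ by $\delta(a\otimes o_h)=x_h^a-s_v^a$, and by $\mathrm{ad}^k$ on the $k$th summand.

For $Q\subset P$, obtain $K^Q$ from $K$ by replacing the factor at each $v\in Q$ with $E_v\otimes(\mathbb Z\oplus\sigma Y_v)$, and setting $d_v(\sigma g\otimes z)=\delta(g)z$. On $W\otimes\Lambda_v\subset Y_v$ the terms $s_v$ cancel. So for $v\notin Q$ there is a filtered inclusion $K^Q\subset K^{Q\cup\{v\}}$. We show that it is an isomorphism on $v$-cokernels.

Put $V=K^Q(\beta,2)$ and $H=H_*(V)$. The $v$-cokernel of $K^Q$ is $H/J$, where
$$J=\sum_{h,h'}(x_h-x_{h'})H+\sum_hJ_h .$$
Here $h,h'$ run over the ends at $v$, and $J_h$ is the image of $H_*(W\otimes\Lambda_h\otimes V)$.

We claim that every $x_h$ preserves $J$. These operators agree modulo $J$, so for each displayed summand it suffices to find one of them that preserves it.

- For $J_h$, use any end other than $h$.
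- For $(x_h-x_{h'})H$, use a third end if there is one.
- If there is no third end, one of $h,h'$ is thick. Its operator commutes on $H$ with both $x_h$ and $x_{h'}$, by Proposition 3(a).

So the $x_h$ induce a single operator on $H/J$. It commutes with itself, because operators at two different ends commute. Thus $H/J$ is an $E_v$-module.

The $v$-cokernel of $K^{Q\cup\{v\}}$ is $(E_v\otimes H)/J'$. The $E_v$-submodule $J'$ is generated by the images of the $x_h-s_v$ and by the images of $H_*(W^{\otimes(k+1)}\otimes\Lambda_h\otimes V)$ under $\mathrm{ad}^k$. The latter images lie in $J$. Indeed, the action of $\mathrm{ad}^k$ is a signed sum of chain maps $y\otimes z\mapsto x_h\cdots x_h\,y\,x_h\cdots x_h\,z$, and $x_h$ preserves $J$.

The action $E_v\otimes H\to H/J$ therefore kills $J'$, and gives a left inverse of $H/J\to(E_v\otimes H)/J'$. The latter map is also onto, since $s_v\equiv x_h$ modulo $J'$. Applying (I) at one vertex after another, we get $\mathcal H(K)\cong\mathcal H(K^P)$.

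**Step 2.** *Long words do not contribute to $\mathcal H$.*

Put $R=\bigotimes_vE_v$. For a piece $U$ let
$$D_U=R\otimes\bigotimes_{h\text{ an end of }U}(\mathbb Z\oplus\sigma Y_h)\otimes M_U,$$
with differential defined by $\delta$ as above. Then $K^P$ is the subcomplex of the tensor product of the $D_U$ over $R$ in which at most one end at each vertex is occupied.

Let $I$ be an interval with left end at $v$ and right end at $w$, where possibly $v=w$. The $R$-module $D_I$ has a basis
$$u,\qquad\sigma^au,\qquad u\sigma^b,\qquad\sigma^au\sigma^b,$$
where $u$ is a word and $\sigma^a,\sigma^b$ mark the occupied left and right ends. The basis elements with at most one label in total span a subcomplex $D_I'$. For each word $aub$ of length at least two, the elements
$$\sigma^au\sigma^b,\qquad(a-s_v^a)u\sigma^b,\qquad\sigma^au(b-s_w^b),\qquad(a-s_v^a)u(b-s_w^b)$$
also span a subcomplex. Their terms without an $s$ run exactly once through the remaining basis elements. So together they span a complement $D_I''$ to $D_I'$.

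If $I$ has only one end, take $D_I'=R$ and let $D_I''$ be spanned by the elements $\sigma^au$ and $(a-s_v^a)u$.

These decompositions respect the sets of occupied ends. Hence $K^P$ splits as a filtered complex, with one summand for each choice of $D_I'$ or $D_I''$ on every interval. Let $K'$ be the summand that uses only the $D_I'$.

Any other summand uses some $D_I''$, say with left end at $v$. On that summand, replacing the initial factor $a-s_v^a$ by $\sigma^a$ is, up to sign, a chain map from the subquotient $(\beta,2)$ to the subquotient $(\beta,1)$. It is a right inverse of $d_v$, so all $v$-cokernels vanish. By (I), $\mathcal H(K^P)=\mathcal H(K')$.

**Step 3.** *For each thick end $h$, the operator $x_h$ extends to a filtered operator $\theta_h$ on $K'$.*

Let $\nu^a:Y_h\to Y_h$ prefix the letter $a$ on the summands $W^{\otimes(k+1)}\otimes\Lambda_h$ with $k<N-1$, and let it vanish on the other summands. Consider the chain map
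$$W\otimes Y_h\to B_h,\qquad a\otimes g\mapsto[x_h^a,\delta g]-\delta\nu^ag.$$
It sends $a\otimes(b\otimes o_h)$ to $[x_h^a,x_h^b]$, equals $\mathrm{ad}^N$ on the last summand, and is zero elsewhere. By Proposition 3(a) it has the form $\partial\eta^a+\eta^a\partial$ for an equivariant homotopy $\eta$.

Write $D_U=V\oplus(\sigma Y_h\otimes V)$, where $V$ is the part with $h$ empty. For $z\in V$ set
$$\theta_h^a(z)=x_h^az,\qquad\theta_h^a(\sigma g\otimes z)=\sigma g\otimes x_h^az+\sigma\nu^ag\otimes z+\eta^a(g)z .$$
The commutator of the differential with $\theta_h^a$ sends $\sigma g\otimes z$ to
$$\big(-[x_h^a,\delta g]+\delta\nu^ag+\partial\eta^ag+\eta^a\partial g\big)z=0.$$
So $\theta_h$ is a chain map. It is $R$-linear and never occupies an empty end, so it induces a filtered operator on $K'$. The $\theta_h$ need not commute.

**Step 4.** *Finite generation.*

Call a species with operators $s_v,\theta_h$ *small* if it has a finite invariant filtration such that on each quotient:

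- the operators commute and make it a finitely generated module;
- $\theta_h=\theta_{h'}$ whenever $h$ and $h'$ are ends of the same piece.

By the Fact, subquotients and extensions of small species are small.

Filter $K'(\alpha)$ by the number of occupied vertices. This removes the maps $d_v$ and $\eta$. Then filter by the number of labels lying outside $R$ and outside the $M_U$ with $U$ thick. This removes $\nu$. Both filtrations are finite, and the graded pieces have the form
$$R\otimes F\otimes\bigotimes_{U\text{ thick}}M_U .$$
Here $F$ has bounded weight and consists of finite complexes of free abelian groups. The operators $s_v$ act on $R$, and $\theta_h$ acts as $x_h$.

By Proposition 3(b), each $H_j(M_U;\mathbb Z)$ has a finite filtration on whose quotients all the $x_h$ agree and define a finitely generated $\mathrm{FI}$-module. The tensor product of a finitely generated $\mathrm{FI}_a$-module and a finitely generated $\mathrm{FI}_b$-module is a finitely generated $\mathrm{FI}_{a+b}$-module. So is their $\operatorname{Tor}^{\mathbb Z}_1$: present one of them as a quotient of a finitely generated free module and use the Fact.

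The Künneth and universal coefficient sequences now show that the graded pieces have small homology in each degree. Hence so does $K'(\alpha)$, and therefore $\mathcal H_i^k(K')$ is small.

Finally, let $h$ be a thick end at $v$. When $v$ is empty, $\theta_h^a-s_v^a$ acts as $\delta(a\otimes o_h)$, so it vanishes on the $v$-cokernels. By (II), we can refine the filtration of $\mathcal H_i^k(K')$ so that $\theta_h=s_v$ on every quotient, for all such pairs $h,v$.

On these quotients equivalent vertices have equal operators. So every quotient is finitely generated under one $s_v$ from each class. These $d(X)$ operators commute on $\mathcal H_i^k(K')$ itself, which proves the theorem. $\square$

## 4. Generating function.

**Definition.** Let $\Omega=\mathbb Q[t,e^t,(1-t)^{-1}]$. A sequence $b(n)$ is *elementary* if $\sum b(n)t^n/n!\in\Omega$.

**Theorem 2.** *Let $X$ be a finite complex with no circle component, and fix $i$. Only finitely many prime powers occur as orders of cyclic summands of the groups $H_i(\mathcal C_n(X);\mathbb Z)$, $n\geq0$. The rank of this group and the number of its summands $\mathbb Z/p^r$, for each $p^r$, are elementary sequences in $n$. In particular, the $i$th Betti number over any field is elementary.*

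*Proof:* By the Künneth theorem the asserted property, taken for all $i$ together, is preserved by tensor products of species of free chain complexes. So we may assume that $X$ is connected, and we use induction on $|P|$.

If $P=\emptyset$, then $X$ is a point, an interval or a thick piece. The first two have homology only in degree zero, with series $1+t$ and $1/(1-t)$. For a thick piece, apply Proposition 2 and the Fact to the integral cohomology. If $\tau$ is its torsion submodule in a given degree, the number of summands $\mathbb Z/p^r$ is $\dim(p^{r-1}\tau/p^r\tau)-\dim(p^r\tau/p^{r+1}\tau)$. Universal coefficients then give the claim for homology.

Now let $P\ne\emptyset$. By (1) and induction, every $K(\alpha)$ with $\alpha\neq0$ has the asserted property. The exact sequence
$$0\to\mathcal H_i^0(X)\to H_i(\mathcal C_\bullet(X);\mathbb Z)\to\mathrm{Cut}_i^1$$
and Theorem 1 show that the torsion of the middle term has bounded exponent.

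With coefficients in $\mathbb Q$ or $\mathbb Z/p^r$, the Euler characteristic of the cutting complex gives
$$[H_i(\mathcal C_\bullet(X))]=\sum_{k\geq0}(-1)^k[\mathcal H_i^k(X)]-\sum_{k\ge1}(-1)^k[\mathrm{Cut}_i^k]\tag{3}$$
for any additive invariant $[\,\cdot\,]$. Hence the rank $b_i(n)$ and the length $l_{i,r}(n)$ of $H_i(\mathcal C_n(X);\mathbb Z/p^r)$ are elementary.

Let $\tau_{i,s}(n)$ be the number of summands $\mathbb Z/p^s$ in degree $i$. By universal coefficients,
$$l_{i,r}=rb_i+\sum_s\min(r,s)(\tau_{i,s}+\tau_{i-1,s}).$$
So $\tau_{i,r}+\tau_{i-1,r}=2l_{i,r}-l_{i,r-1}-l_{i,r+1}$, and induction on $i$ finishes the proof. $\square$

*Note:* The circle has to be excluded. Its two nonzero Betti numbers equal $(n-1)!$ for $n\geq 1$, which produces $\log(1-t)$.

**Theorem 3.** *Let $X$ be as in Theorem 2. For every $i$ and every partition $\lambda$, the multiplicity of the irreducible representation $V_{(n-|\lambda|,\lambda)}$ of the symmetric group in $H_i(\mathcal C_n(X);\mathbb Q)$ is a polynomial in $n$ for large $n$.*

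*Proof:* Let $\lambda$ have $r-1$ parts. For a rational species $V$, let $\operatorname{ch}V\in\mathbb Z[[z_1,\dots,z_r]]$ be the character of $GL_r$ on $\bigoplus_nV(n)\otimes_{\mathfrak S_n}(\mathbb Q^r)^{\otimes n}$. It is additive and multiplicative, and $\operatorname{ch}T=1/(1-z_1-\dots-z_r)$.

This construction takes a finitely generated $\mathrm{FI}_d$-module to a finitely generated multigraded module over $\operatorname{Sym}(\mathbb Q^d\otimes\mathbb Q^r)$. Its character is therefore a polynomial divided by $\prod_j(1-z_j)^d$. Rational representations of symmetric groups are self-dual, so Proposition 2 covers the homology of thick complexes. The same induction, using (3), now gives
$$\operatorname{ch}H_i(\mathcal C_\bullet(X))\in\mathbb Z\Big[z_1,\dots,z_r,\frac1{1-z_1},\dots,\frac1{1-z_r},\frac1{1-z_1-\dots-z_r}\Big].$$

The multiplicity in question is the coefficient of $z_1^{n-|\lambda|+r-1}z_2^{\lambda_1+r-2}\cdots z_r^{\lambda_{r-1}}$ in the product of this series with $\prod_{j<k}(z_j-z_k)$. Extracting the fixed monomial in $z_2,\dots,z_r$ leaves an element of $\mathbb Z[z_1,(1-z_1)^{-1}]$, whose coefficients are eventually polynomial. $\square$

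## 5. Formula for $\mathfrak{po}$.

Fix a field and put $b_i(n)=\dim H_i(\mathcal C_n(X))$. Define
$$\mathfrak{po}_X(q,t)=\sum_{i,n}b_i(n)\,q^i\frac{t^n}{n!},\qquad f_v(q,t)=q\Big(t\sum_k\dim\widetilde H_k(L_v)\,q^k-1\Big).$$
For a connected complex $Y$ with $P(Y)\ne\emptyset$, let
$$\mathfrak{co}_Y(q,t)=\sum_{i,k,n}(-1)^k\dim\mathcal H_i^k(Y)(n)\,q^i\frac{t^n}{n!}.$$
If $Y$ is a single thick piece, put $\mathfrak{co}_Y=\mathfrak{po}_Y$ and $d(Y)=1$.

For $A\subset P$, let $m(A)$ be the number of components of $X-A$ that are intervals, and let $j(A)$ be the number of other components.

**Theorem 4.** *Let $X$ be connected, with $P\neq\emptyset$. Then*
$$\mathfrak{po}_X=\sum_{A\subset P}\frac{\prod_{v\in A}f_v}{(1-t)^{m(A)}}\prod_Y\mathfrak{co}_Y,\tag{4}$$
*where $Y$ runs over the components of $X-A$ that are not intervals. The coefficient of each $q^i$ in $\mathfrak{co}_Y$ lies in $\sum_{j=0}^{d(Y)}\mathbb Q[t]e^{jt}$, and the coefficient of $q^0$ is $e^t$.*

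*Proof:* By (1), the Euler characteristics of the cutting complexes give
$$\mathfrak{co}_Y=\sum_{A\subset P(Y)}\prod_{v\in A}(-f_v)\,\mathfrak{po}_{Y-A}.$$
The right side is defined for every complex $Y$. It is multiplicative under disjoint union and equals $1/(1-t)$ for an interval. Inclusion–exclusion over the subsets of $P$ gives (4).

The form of the coefficients follows from Theorem 1, Proposition 2 and the Fact. Modulo $q$ we have $\mathfrak{co}_Y=\mathfrak{po}_Y=e^t$, since $Y$ contains a tripod and so has connected configuration spaces. $\square$

*Note:* The cohomology of (2) contains each cokernel twice, so $1+q$ divides $\mathfrak{co}_Y$ when $P(Y)\ne\emptyset$. At $q=-1$ only $A=P$ survives in (4). The factors $f_v(-1,t)=1+(1-\chi L_v)t$ are the vertex factors of Gal's formula.

To state the growth rates, write $f_v(q,1)=\kappa_vq^{c_v}+\text{higher terms}$. If $\operatorname{val}(v)\ge3$, then $c_v=1$ and $\kappa_v=\operatorname{val}(v)-2$. If $\operatorname{val}(v)=2$, then $c_v=k+1$ and $\kappa_v=\dim H_k(L_v)$ for the least $k\ge1$ with $H_k(L_v)\ne0$; we put $c_v=\infty$ if there is no such $k$. Set
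$$c(A)=\sum_{v\in A}c_v,\qquad m_i=\max_{c(A)\le i}m(A),\qquad j_i=\max_{|A|\le i}j(A).$$

**Corollary.** *Let $X$ be as in Theorem 4 and let $i\geq1$.*

(a) *There are a constant $C$ and a polynomial $g_i$ with coefficients in $\mathbb Q[e]$ such that*
$$b_i(n)=n!\,g_i(n)+O(C^n).$$
*The degree of $g_i$ is less than $m_i$, and $g_i=0$ if $m_i=0$. If $m_i>m_{i-1}$, then*
$$b_i(n)\sim\frac{n!\,n^{m_i-1}}{(m_i-1)!}\sum_{c(A)=i,\ m(A)=m_i}e^{j(A)}\prod_{v\in A}\kappa_v .$$

(b) *Suppose that $X$ has no maximal edge. Then $b_i(n)=\sum_{j=1}^{j_i}g_{i,j}(n)j^n$ for large $n$, with polynomials $g_{i,j}$. If $j_i>j_{i-1}$, then*
$$b_i(n)\sim n^ij_i^{\,n-i}\sum_{|A|=i,\ j(A)=j_i}\ \prod_{v\in A}(\operatorname{val}(v)-1).$$
*In particular, $b_0,\dots,b_i$ are all eventually polynomial if and only if no set of at most $i$ points disconnects $X$.*

*Proof:* (a) An element of $\Omega$ is the sum of its principal part at $t=1$, whose coefficients lie in $\mathbb Q[e]$, and an entire function of exponential type. This gives $g_i$ and the error term.

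It remains to find the order of the pole. At each vertex with two ends, split the summand $q(t-1)$ off $f_v$, and expand (4). Consider a term in which $A=A'\sqcup A''$ and $q(t-1)$ is chosen exactly on $A''$.

The number $m(A)$ counts the interval pieces with all their ends at $A$, and a vertex of $A''$ meets at most one interval piece. So the term has a pole of order at most $m(A)-|A''|\le m(A')$. It is also divisible by $q^{c(A')+|A''|}$. In degree $i$ the order of the pole is therefore at most $m_i$.

If $m_i>m_{i-1}$, this order requires $c(A')=i$ and $A''=\emptyset$. Each $\mathfrak{co}_Y$ then contributes only its constant term $e^t$, which gives the formula.

(b) Here $m(A)=0$ and every $d(Y)$ equals $1$. The term of (4) indexed by $A$ is divisible by $q^{|A|}$ and has degree at most $j(A)$ in $e^t$. If $j_i>j_{i-1}$, the coefficient of $q^ie^{j_it}$ is $\sum_A\prod_{v\in A}((\operatorname{val}(v)-1)t-1)$, summed over the stated sets $A$. This gives the asymptotics.

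For the last claim, every point outside $P$ has connected link. So a finite set disconnects $X$ only if its essential vertices do. $\square$

For graphs, the leading term in (a) is the one found in [HKW, Theorem 1.2].

*Example:* The argument does not evaluate $\mathfrak{co}_X$ in general. For a graph, however, $K'$ is an explicit bounded complex of finitely generated free $R$-modules. For a star $K'=R=E$, and $\mathfrak{co}=(1+q)e^t$. For the tree shaped like the letter H, $K'=D_I'$ with $I$ the middle edge, and its nine subquotients give
$$\mathfrak{co}=(1+q)\big(e^t+q(1-t)e^{2t}\big).$$
For this tree (4) yields
$$\sum_nb_1(n)\frac{t^n}{n!}=e^t+(1-t)e^{2t}+\frac{2(2t-1)e^t}{(1-t)^2}=3\,\frac{t^2}{2!}+31\,\frac{t^3}{3!}+\cdots.$$
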